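\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear,round]{natbib}
\usepackage[margin=1.1in]{geometry}

\newcommand{\ii}{\mathrm{i}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\begin{document}

\title[The Hurwitz zeta function on short intervals]{A limit law for the maximum of the Hurwitz zeta function on short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

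\begin{abstract}
Let $\tau$ be uniform on $[T,2T]$. We prove that, for almost every $\alpha\in(0,1]$ and every $-1<\theta<1$,
\[
\max_{|h|\le\log^\theta T}\frac{|\zeta(\frac12+\ii\tau+\ii h,\alpha)|^2}{\log T}-(1+\theta)\log\log T-\frac12\log\log\log T
\]
converges in distribution to an explicit Gumbel law. The case $\theta=0$ solves the Fyodorov--Hiary--Keating problem for almost every Hurwitz zeta function, including the limit law, which is unknown for the Riemann zeta function. We also obtain an asymptotic formula for every positive moment over such an interval, valid with probability tending to one. These local moments have the Gaussian values that Heap and Sahay conjectured for the global ones, and they do not freeze. The results are unconditional. They follow from a comparison, uniform over the interval, with a band-limited Gaussian process.
\end{abstract}

\maketitle
\tableofcontents

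\section{Introduction}

\subsection{Value distribution over long intervals}

For $0<\alpha\le1$, the Hurwitz zeta function is the meromorphic continuation of
\[
\zeta(s,\alpha)=\sum_{n\ge0}(n+\alpha)^{-s},\qquad \operatorname{Re}s>1.
\]
It equals the Riemann zeta function at $\alpha=1$, and it is a combination of Dirichlet $L$-functions when $\alpha$ is rational. For irrational $\alpha$ there is still a functional equation, but there is no Euler product. This makes $\zeta(s,\alpha)$ a standard test of which properties of $\zeta(s)$ are due to the primes.

The difference is visible in the moments on the critical line. The mean square over $[T,2T]$ is asymptotic to $\log T$ for every $\alpha$, see \citet{Rane80}. For rational $\alpha$, the fourth moment has order $(\log T)^4$, see \citet{Sahay}. In contrast, \citet{HeapSahay} showed that the $2k$-th moment has order $(\log T)^k$ for $0\le k\le2$ when $\alpha$ is irrational with irrationality exponent less than $3$. They conjectured that the values of $\zeta(\frac12+\ii t,\alpha)$ are Gaussian and that, for almost every $\alpha$,
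\begin{equation}\label{eq:HS}
\frac1T\int_T^{2T}|\zeta(\tfrac12+\ii t,\alpha)|^{2k}\rd t\sim k!\,(\log T)^k,\qquad k=1,2,\dots.
\end{equation}
We are not aware of a bound of the right order for any moment beyond the fourth.

\subsection{The local maximum and the local moments}

Let $\tau$ be uniformly distributed on $[T,2T]$. \citet{FHK} and \citet{FK} posed the problem of finding the law of the maximum of a zeta function over a short interval around $\frac12+\ii\tau$. For the Riemann zeta function, they predicted that
\begin{equation}\label{eq:FHK}
\max_{|h|\le1}\log|\zeta(\tfrac12+\ii\tau+\ii h)|-\log\log T+\tfrac34\log\log\log T
\end{equation}
converges in distribution. The leading order is due to \citet{Najnudel}, in part under the Riemann hypothesis, and to \citet{ABBRS}. Tightness was proved by \citet{ABR1,ABR2}. On intervals $|h|\le\log^\theta T$, \citet{AOR} found the exponents of the maximum and of the moments, and showed that the high moments freeze, in the sense that they are governed by the maximum. The convergence in law of \eqref{eq:FHK} is open.

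Much less is known for irrational $\alpha$. The proofs just mentioned rest on the Euler product, and the fourth moment only places the maximum over a typical unit interval below $(\log T)^{3/4+o(1)}$. We determine its size and its limit law for almost every $\alpha$. Put
\[
m_\theta(T)=(1+\theta)\log\log T+\frac12\log\log\log T+\frac12\log\frac{1+\theta}{3\pi}.
\]

\begin{theorem}[Local maximum]\label{thm:max}
For almost every $\alpha\in(0,1]$, the following holds. For all $-1<\theta<1$ and $y\in\R$,
\[
\lim_{T\to\infty}\P\bigg(\max_{|h|\le\log^\theta T}\frac{|\zeta(\frac12+\ii\tau+\ii h,\alpha)|^2}{\log T}\le m_\theta(T)+y\bigg)=\exp(-e^{-y}).
\]
\end{theorem}

\begin{proof}
See Section~\ref{sec:final}.
\end{proof}

The parameter $\alpha$ is fixed in this statement, and $\tau$ is the only source of randomness. In particular, the maximum is asymptotic to $\sqrt{(1+\theta)\log T\log\log T}$ with probability $1-o(1)$. We know of no earlier limit law for the short-interval maximum of a fixed zeta function on its critical line.

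\begin{theorem}[Local moments]\label{thm:moments}
For almost every $\alpha\in(0,1]$, the following holds for all $-1<\theta<1$, with $H=\log^\theta T$.
\begin{enumerate}
\item[(i)] Let $\varphi:\C\to\R$ be continuous, with $\varphi(z)\ll e^{\gamma|z|^2}$ for some $\gamma<1$. Then, in probability,
\[
\frac1{2H}\int_{-H}^H\varphi\bigg(\frac{\zeta(\frac12+\ii\tau+\ii h,\alpha)}{\sqrt{\log T}}\bigg)\rd h\longrightarrow\frac1\pi\int_\C\varphi(z)e^{-|z|^2}\rd^2z.
\]
In particular, for every $\beta>0$, with probability $1-o(1)$,
\begin{equation}\label{eq:localmoments}
\frac1{2H}\int_{-H}^H|\zeta(\tfrac12+\ii\tau+\ii h,\alpha)|^\beta\rd h=\big(\Gamma(1+\tfrac\beta2)+o(1)\big)(\log T)^{\beta/2}.
\end{equation}
\item[(ii)] For every $\gamma\ge1$, with probability $1-o(1)$,
\[
\frac1{2H}\int_{-H}^H\exp\bigg(\gamma\,\frac{|\zeta(\frac12+\ii\tau+\ii h,\alpha)|^2}{\log T}\bigg)\rd h=(\log T)^{(\gamma-1)(1+\theta)+o(1)}.
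\]
\end{enumerate}
\end{theorem}

\begin{proof}
See Section~\ref{sec:final}.
\end{proof}

Thus the formula \eqref{eq:HS} holds for every $k$ on almost all short intervals, and no power moment freezes. By (ii), freezing occurs instead for exponential moments, at $\gamma=1$. We do not obtain \eqref{eq:HS} itself, since rare intervals could dominate the global average.

Some exceptional $\alpha$ must be allowed, even among transcendental numbers. Consider the expectation of $\min(1,|\zeta(\frac12+\ii\tau,\alpha)|/\sqrt{\log T})$. It has a positive limit whenever (i) holds. For rational $\alpha$ it tends to zero, by the central limit theorem of \citet{Selberg} for Dirichlet $L$-functions. Since it is continuous in $\alpha$ for each $T$, its lower limit is zero on a dense $G_\delta$ set. Our proof does not decide whether any particular irrational number is exceptional.

The condition $\theta>-1$ is natural, because the function varies on the scale $1/\log T$. The condition $\theta<1$ is a limitation of the method, which uses no moment beyond the fourth.

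\begin{conjecture}
Theorems~\ref{thm:max} and~\ref{thm:moments} hold for every $\theta>-1$.
\end{conjecture}

\subsection{Relation to a Gaussian model}

The usual models for \eqref{eq:FHK} are branching random walks and characteristic polynomials of random unitary matrices. For the latter, convergence in law of the maximum was proved by \citet{PZ}; see also \citet{LNPZ}. The model for $\zeta(s,\alpha)$ is closer to the random trigonometric polynomials of \citet{SZ}. Write $L=\log T$ and
\begin{equation}\label{eq:ZG}
Z(h)=\frac{\zeta(\frac12+\ii\tau+\ii h,\alpha)}{\sqrt L},\qquad G(h)=\frac1{\sqrt L}\int_0^Le^{-\ii\lambda h}\rd W(\lambda).
\end{equation}
Here $W$ is a rotation invariant complex Gaussian white noise, independent of $\tau$, with $\E|\mathrm dW|^2=\mathrm d\lambda$.

Fix $\delta\in(0,1)$, and consider the grid
\[
\mathcal H=L^{-5}\Z\cap[-L^{1-\delta},L^{1-\delta}].
\]
For $x\in\C^{\mathcal H}$, let $\|x\|=\max_{h\in\mathcal H}|x(h)|$, and let $(x_a)$ denote the $O(L^6)$ real coordinates of $x$. For a smooth function $\Phi:\C^{\mathcal H}\to\R$, set
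\[
[\Phi]_k=\sup_x\sum_{a_1,\dots,a_k}|\partial_{a_1}\cdots\partial_{a_k}\Phi(x)|,\qquad [\Phi]=\max_{0\le k\le4}[\Phi]_k,
\]
where $[\Phi]_0=\sup|\Phi|$. Both theorems above are deduced from the following one.

\begin{theorem}[Gaussian comparison]\label{thm:comparison}
Let $T$ be large in terms of $\delta$, and let $[\Phi]\le1$. Then
\[
\big|\E[\Phi(Z)]-\E[\Phi(G)]\big|\le L^{-\delta/100}
\]
for all $\alpha\in[\delta,1]$ outside a set of measure at most $\exp(-L^{\delta/100})$, which may depend on $\Phi$.
\end{theorem}

\begin{proof}
See Section~\ref{sec:comparison}.
\end{proof}

\begin{notation}
The symbols $\P$ and $\E$ refer to $\tau$ and $W$, and never to $\alpha$. We write $\E_W$ for the expectation with $\tau$ fixed, $e(x)=e^{2\pi\ii x}$, and $d(n)$ for the number of divisors of $n$. Throughout, $T$ is large and implied constants may depend on $\delta$. Unless another range is indicated, $\alpha\in[\delta,1]$.
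\end{notation}

\subsection{Outline of the argument}

The approximate functional equation expresses $Z$ through the terms $(n+\alpha)^{-1/2-\ii t}$ and $e(-n\alpha)n^{-1/2+\ii t}$ with $n\ll\sqrt T$. Every dyadic range of $n$ carries the same variance. The sums therefore cannot be shortened to length $T^{o(1)}$, as the method of moments would require.

We exploit instead the dependence on $\alpha$. A term of the first kind oscillates in $\alpha$ at speed about $T/n$, and a term of the second kind at speed about $n$. The dyadic ranges are thus ordered by speed, from $1$ to $T$, as in a lacunary series. We group them into long blocks separated by short ones, following the classical device of \citet{Bernstein}.

Consider one long block, and let $\alpha$ move in an interval so short that the slower long blocks hardly change. If the interval is not too short, the given block runs through many functions of $\tau$ that are nearly orthogonal. By Bessel's inequality, few of them can correlate with a prescribed function of the slower blocks. The same holds for the centred quadratic expressions in the block. Hence, for most $\alpha$, each block behaves as if it had the right conditional mean and covariance given the slower ones. This is Proposition~\ref{prop:decouple}, and it needs only second and fourth moments.

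In Section~\ref{sec:gauss}, we replace the blocks by Gaussian processes one at a time. The use of Lindeberg's method with a smoothed maximum and with $\ell^1$ norms of derivatives comes from \citet{Chatterjee} and \citet{CCK}. Although $Z$ varies on the scale $1/L$, the modulus of a single block varies on a scale close to $1$. The sum of the fourth moments of the suprema of the blocks is therefore about $L^{\theta-1}$, which is small when $\theta<1$. The exceptional sets of $\alpha$ are small enough for the Borel--Cantelli lemma, and a theorem of \citet{Lindgren} gives the law of the maximum of $G$.

\section{Estimates for blocks}

\subsection{Decomposition and discretization}

Let $\omega(t)=(t/2\pi)^{-\ii t}e^{\ii(t+\pi/4)}$. For $|h|\le L$, Taylor's formula gives
\[
\omega(\tau+h)=\omega(\tau)(\tau/2\pi)^{-\ii h}\big(1+O(L^2/T)\big).
\]
Replacing $\tau+h$ by $\tau$ in the length of the sums in Lemma~\ref{lem:afe} affects at most one term in each. Hence $Z(h)=\widetilde Z(h)+O(T^{-1/5})$ for $|h|\le L$, where
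\begin{equation}\label{eq:Ztilde}
\sqrt L\,\widetilde Z(h)=\sum_{0\le n\le\sqrt{\tau/2\pi}}\frac1{(n+\alpha)^{1/2+\ii\tau+\ii h}}+\omega(\tau)\Big(\frac\tau{2\pi}\Big)^{-\ii h}\sum_{1\le n\le\sqrt{\tau/2\pi}}\frac{e(-n\alpha)}{n^{1/2-\ii\tau-\ii h}}.
\end{equation}

Set
\[
r=L^{\delta/24},\qquad w=L^{\delta/12},\qquad R=e^r.
\]
Note that $R$ exceeds every fixed power of $L$. Cut $(R,\sqrt T/R]$ into consecutive intervals $(N,N']$ with $\log(N'/N)$ alternately equal to $w$ and to $r$, the last one being truncated if necessary. We call these intervals \emph{long} and \emph{short}, respectively. Each gives a \emph{direct} block and a \emph{dual} block, defined as follows. Let
\[
P_\alpha(t)=\sum_{N<n\le N'}u_n(\alpha,t),\qquad
u_n(\alpha,t)=\begin{cases}(n+\alpha)^{-1/2-\ii t}&\text{(direct)},\\ e(-n\alpha)\,n^{-1/2+\ii t}&\text{(dual)}.\end{cases}
\]
The block $X$, its range of speeds $[M,M']$ and its band $\Lambda$ are
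\begin{align*}
\text{direct:}\quad&X(h)=L^{-1/2}P_\alpha(\tau+h),\\
&[M,M']=[T/N',T/N],\qquad\Lambda=(\log N,\log N'];\\[1mm]
\text{dual:}\quad&X(h)=L^{-1/2}\omega(\tau)(\tau/2\pi)^{-\ii h}P_\alpha(\tau+h),\\
&[M,M']=[N,N'],\qquad\Lambda=\log(\tau/2\pi)-(\log N,\log N'].
\end{align*}
There are at most $L$ blocks, and their bands are disjoint subsets of $[0,L]$. The Gaussian counterpart of $X$ is
\[
G_\Lambda(h)=L^{-1/2}\int_\Lambda e^{-\ii\lambda h}\rd W(\lambda).
\]
It does not depend on $\alpha$. Given $\tau$, the counterparts of distinct blocks are independent.

A family of blocks $X_1,\dots,X_J$ is \emph{separated} if $M'_j\le M_{j+1}/R$ for $1\le j<J$. All dual speeds are at most $\sqrt T/R$, and all direct speeds are at least $R\sqrt T$. Consequently, the long blocks form a separated family when ordered by speed, and so do the short blocks. We denote their sums by $S^{\rm long}$ and $S^{\rm short}$.

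\begin{lemma}\label{lem:reduction}
Uniformly in $\alpha$, the following hold.
\begin{enumerate}
\item[(i)] $\E\|Z-S^{\rm long}-S^{\rm short}\|\ll L^{-\delta/4}$.
\item[(ii)] With probability $1-O(1/L)$, both $Z$ and $G$ vary by $O(L^{-2})$ on every subinterval of $[-L,L]$ of length $L^{-5}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The blocks omit four pieces of \eqref{eq:Ztilde}, namely the ranges $n\le R$ and $n>\sqrt T/R$ in each sum. In each piece, the squared moduli of the terms add up to $O(r)$, and the frequencies in $h$ lie in an interval of length $O(r)$. Multiply the piece by a factor $e^{\ii\lambda h}$ that moves this interval to the origin. By Lemma~\ref{lem:meanvalue}, the piece and its derivative then have mean square $O(r^3)$. By \eqref{eq:sobolev}, the mean square of its supremum on $|h|\le L^{1-\delta}$ is $O(L^{1-\delta}r^3)$. After division by $L$, this is $O(L^{-\delta/2})$, and (i) follows.

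Lemma~\ref{lem:meanvalue} also gives $\E|\widetilde Z^{(k)}(h)|^2\ll L^{2k}$ for $k=1,2$, and the same bounds hold for $G$. By \eqref{eq:sobolev}, we get $\E\sup_{|h|\le L}(|\widetilde Z'|^2+|G'|^2)\ll L^5$. Both derivatives are thus at most $L^3$ with probability $1-O(1/L)$, which proves (ii).
\end{proof}

\subsection{Moment estimates}

Call a function $\cE(\alpha)\ge0$ \emph{negligible} if
\[
\int_\delta^1\cE(\alpha)\rd\alpha\ll L^{O(1)}R^{-1/10}.
\]
All such bounds below are uniform, so a sum of $L^{O(1)}$ negligible functions is negligible. By Markov's inequality, a negligible function is at most $1/L$ outside a set of measure $R^{-1/20}$.

Fix a block, and put
\[
\Delta=R^{1/2}/M.
\]
Since $M\ge R$, we have $\Delta\le R^{-1/2}$. A quadruple $\mathbf n=(n_1,n_2,n_3,n_4)$ of integers in $(N,N']$ is \emph{diagonal} if $\{n_1,n_2\}=\{n_3,n_4\}$. The next lemma disposes of all other quadruples. In the direct case, the count is an averaged and much easier form of the one studied by \citet{HeapSahay}. In the dual case, the additive twist cancels the multiplicative coincidences, as it does in \citet{BNR}.

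\begin{lemma}\label{lem:offdiag}
Let $|\eta_1|,\dots,|\eta_4|\le\Delta$, and let $|c(\mathbf n)|\le1$. In the direct case, $c(\mathbf n)$ may depend on $\alpha$. Write $v_i=u_{n_i}(\alpha+\eta_i,\tau)$. Then
\[
\int_0^1\bigg|\sum_{\mathbf n\text{ not diagonal}}c(\mathbf n)\,\E[v_1v_2\overline{v_3v_4}]\bigg|\rd\alpha\ll L^6R^{-1/2}.
\]
\end{lemma}

\begin{proof}
Put $D=n_1n_2-n_3n_4$ and $k=n_1+n_2-n_3-n_4$. The quadruple is diagonal exactly when $D=k=0$. We shall use
\begin{equation}\label{eq:divisor}
\sum_{\mathbf n}\frac{(n_1n_2n_3n_4)^{-1/2}}{1+|D|}\le\sum_{u,v\le T}\frac{d(u)d(v)}{\sqrt{uv}\,(1+|u-v|)}\ll L\sum_{u\le T}\frac{d(u)^2}u\ll L^5.
\end{equation}

Suppose first that the block is direct. Let $U=\prod_{i=1,2}(n_i+\alpha+\eta_i)$ and $V=\prod_{i=3,4}(n_i+\alpha+\eta_i)$. Then $U,V\ll T/R^2$. Since $\Delta N'=R^{1/2}N'^2/T\le R^{-3/2}$, we also have
\[
U-V=D+k\alpha+O(R^{-3/2}).
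\]
If $|D+k\alpha|\ge1/R$, it follows that $T|\log(U/V)|\gg R^2|D+k\alpha|$. In all cases, \eqref{eq:osc} therefore gives
\[
|\E[v_1v_2\overline{v_3v_4}]|\ll(n_1n_2n_3n_4)^{-1/2}\min\Big(1,\frac1{R|D+k\alpha|}\Big).
\]
Let $(D,k)\ne(0,0)$. The integral of the minimum over $\alpha\in[0,1]$ is $\ll1/(R|D|)$ if $|D|\ge2|k|$, and it is $\ll L/(R|k|)$ otherwise. Both bounds are $\ll L/(R(1+|D|))$. By \eqref{eq:divisor}, the total is $O(L^6/R)$.

Suppose now that the block is dual. By \eqref{eq:osc} and \eqref{eq:divisor}, the terms with $D\ne0$ contribute $O(L^5/R^2)$. The remaining terms form a trigonometric polynomial $\sum_{0<|k|\le T}c_ke(-k\alpha)$. When $D=0$, there are positive integers $p,q,p',q'$ such that
\[
n_1=pq,\quad n_2=p'q',\quad n_3=pq',\quad n_4=p'q,\qquad\text{and then}\qquad k=(p-p')(q-q').
\]
The modulus of the corresponding term is at most $(pp'qq')^{-1}\le R^{-1/2}(pp'qq')^{-3/4}$, because $n_1n_2>R^2$. For $u\ge1$, we have $\sum_{p\ge1}(p(p+u))^{-3/4}\ll u^{-1/2}$. Summing over the factorizations of $k$ gives
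\[
|c_k|\ll R^{-1/2}d(|k|)\,|k|^{-1/2}.
\]
By Parseval's identity, the polynomial has $L^2$ norm $O(L^2R^{-1/2})$.
\end{proof}

\begin{lemma}\label{lem:fourth}
For every block $X$, there is a negligible $\cE$ such that
\[
\E\|X\|^4+\E\|G_\Lambda\|^4\ll L^{-1-\delta/2}+\cE(\alpha).
\]
\end{lemma}

\begin{proof}
Let $Q(h)=N^{\pm\ii h}P_\alpha(\tau+h)$, with the plus sign for a direct block and the minus sign for a dual one. Differentiation multiplies the $n$-th term of $Q$ by a factor $O(w)$, which does not depend on $\alpha$ in the dual case. Since $\sum_{N<n\le N'}1/n\ll w$, the diagonal quadruples contribute $O(w^6)$ to $\E[|Q(h)|^4+|Q'(h)|^4]$. The others are negligible by Lemma~\ref{lem:offdiag}, uniformly in $h$. By \eqref{eq:sobolev},
\[
\E\|X\|^4\ll L^{-2}\cdot L^{1-\delta}w^6+\cE(\alpha)=L^{-1-\delta/2}+\cE(\alpha).
\]
The same computation applies to $G_\Lambda$, with no error term, since $\Lambda$ has length at most $w$.
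\end{proof}

\subsection{Decorrelation in the parameter}

For $h,h'\in\mathcal H$, consider the three functions of $\tau$ given by
\begin{equation}\label{eq:Y}
\begin{gathered}
Y^{(1)}_\alpha=P_\alpha(\tau+h),\qquad Y^{(2)}_\alpha=P_\alpha(\tau+h)P_\alpha(\tau+h'),\\
Y^{(3)}_\alpha=\sum_{\substack{N<n,n'\le N'\\ n\ne n'}}u_n(\alpha,\tau+h)\overline{u_{n'}(\alpha,\tau+h')}.
\end{gathered}
\end{equation}
We show that moving $\alpha$ by about $\Delta$ typically makes each of them nearly orthogonal to its original value.

\begin{lemma}\label{lem:decorrelation}
If $Y$ is any of the three functions in \eqref{eq:Y}, then
\[
\frac1\Delta\int_{-\Delta}^\Delta\int_0^1\big|\E[Y_\alpha\overline{Y_{\alpha+\eta}}]\big|\rd\alpha\rd\eta\ll R^{-1/5}.
\]
\end{lemma}

\begin{proof}
Since $M\Delta=R^{1/2}$, it suffices to prove that, for $0<|\eta|\le\Delta$,
\begin{equation}\label{eq:pointwise}
\int_0^1\big|\E[Y_\alpha\overline{Y_{\alpha+\eta}}]\big|\rd\alpha\ll L^6\bigg(R^{-1/4}+\min\Big(1,\frac{R^{1/4}}{M|\eta|}\Big)\bigg).
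\end{equation}
Expand the product. For $Y^{(1)}$, a pair $n\ne n'$ has frequency $\gg|n-n'|/\sqrt T$ in $\tau$, so these pairs contribute $O(L^2T^{-1/2})$ by \eqref{eq:osc}. For $Y^{(2)}$ and $Y^{(3)}$, Lemma~\ref{lem:offdiag} removes the non-diagonal quadruples. In the case of $Y^{(3)}$, the condition $n\ne n'$ forces a diagonal quadruple to use the same ordered pair $(n,n')$ in $Y_\alpha$ and in $Y_{\alpha+\eta}$. In every case, the moduli of the remaining terms add up to $O(L^2)$.

Let the block be direct. For $Y^{(1)}$ and $Y^{(2)}$, the frequency of a remaining term is a sum of one or two numbers $\log\frac{n+\alpha+\eta}{n+\alpha}$ of the same sign. Its modulus is $\gg|\eta|/N'=M|\eta|/T$, and \eqref{eq:pointwise} follows from \eqref{eq:osc}. For $Y^{(3)}$, the modulus of the frequency is
\[
\bigg|\log\frac{(n+\alpha)(n'+\alpha+\eta)}{(n'+\alpha)(n+\alpha+\eta)}\bigg|\gg\frac{|\eta|\,|n-n'|}{nn'}\ge\frac{M|\eta|}T\cdot\frac{|n-n'|}{\min(n,n')}.
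\]
The pairs with $0<|n-n'|\le R^{-1/4}\min(n,n')$ have total weight $O(LR^{-1/4})$. Applying \eqref{eq:osc} to the other pairs gives \eqref{eq:pointwise}.

Let the block be dual, and put $\Sigma(v)=\sum_{N<n\le N'}e(n\eta)n^{-1+\ii v}$. For $Y^{(1)}$, $Y^{(2)}$ and $Y^{(3)}$, the remaining terms add up respectively to
\[
\Sigma(0),\qquad\Sigma(0)^2+\Sigma(h-h')\Sigma(h'-h)+O(1/R),\qquad|\Sigma(0)|^2+O(1/R).
\]
Partial sums of $e(n\eta)$ are $O(1/|\eta|)$, and $N=M$. Summation by parts and the trivial bound give $\Sigma(v)\ll L\min(1,1/(M|\eta|))$ for $|v|\le2L$. This proves \eqref{eq:pointwise}.
\end{proof}

Now let $X_1,\dots,X_J$ be a separated family, with Gaussian counterparts $G_1,\dots,G_J$. Write $S_j=X_1+\dots+X_j$, with $S_0=0$, and let $C_{j,ab}=\E_W[G_{j,a}G_{j,b}]$ denote the covariances of the real coordinates of $G_j$.

\begin{proposition}\label{prop:decouple}
Let $g:\C^{\mathcal H}\times[T,2T]\to\R$ be measurable and independent of $\alpha$, with
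\[
|g|\le1,\qquad|g(x,t)-g(x',t)|\le\|x-x'\|.
\]
Let $Y$ be either $X_{j,a}$ or $X_{j,a}X_{j,b}-C_{j,ab}$. Then $|\E[g(S_{j-1},\tau)Y]|$ is negligible.
\end{proposition}

\begin{proof}
Let $M$ and $\Delta$ be those of $X_j$. Cut $[\delta,1]$ into $O(1/\Delta)$ intervals $I$ of length at most $\Delta$, and choose a point $\alpha_I$ in each.

We first replace $\alpha$ by $\alpha_I$ in the slower blocks. Differentiating term by term and using Lemma~\ref{lem:meanvalue}, we find that, for $i<j$ and $h\in\mathcal H$,
\[
\big(\E|\partial_\alpha X_i(h)|^2\big)^{1/2}\ll M_i'\le M/R.
\]
Sum over $i$ and $h$, and integrate from $\alpha_I$ to $\alpha\in I$. This gives
\[
\big(\E\|S_{j-1}(\alpha)-S_{j-1}(\alpha_I)\|^2\big)^{1/2}\ll L^7\Delta M/R=L^7R^{-1/2}.
\]
Also, $\int_\delta^1\E[Y^2]\rd\alpha\ll1$ by Lemma~\ref{lem:fourth}. By the Cauchy--Schwarz inequality, we may therefore replace $g(S_{j-1},\tau)$ on $I$ by $g_I(\tau)=g(S_{j-1}(\alpha_I),\tau)$, at a negligible cost.

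Next we reduce to the functions \eqref{eq:Y}. Comparing a sum with an integral shows that the terms with $n=n'$ in $X_j(h)\overline{X_j(h')}$ add up to
\[
\frac1L\int_{\Lambda_j}e^{-\ii\lambda(h-h')}\rd\lambda+O(1/R)=\E_W\big[G_j(h)\overline{G_j(h')}\big]+O(1/R).
\]
Moreover, $\E_W[G_j(h)G_j(h')]=0$. Up to $O(1/R)$, the function $Y$ is thus a linear combination of $O(1)$ of the functions \eqref{eq:Y} and their conjugates. The coefficients are bounded and do not depend on $\alpha$, so they can be absorbed into $g_I$. It remains to treat a function $Y_\alpha$ from \eqref{eq:Y}, with arbitrary complex $g_I(\tau)$ of modulus at most $1$.

Choose $c(\alpha)$ of modulus one such that $c(\alpha)\E[g_IY_\alpha]\ge0$. Then
\[
\int_I|\E[g_IY_\alpha]|\rd\alpha=\E\Big[g_I\int_Ic(\alpha)Y_\alpha\rd\alpha\Big]\le\Big(\int_I\int_I\big|\E[Y_\alpha\overline{Y_{\alpha'}}]\big|\rd\alpha\rd\alpha'\Big)^{1/2}.
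\]
By the Cauchy--Schwarz inequality and Lemma~\ref{lem:decorrelation}, the sum of the right-hand side over the $O(1/\Delta)$ intervals is $O(R^{-1/10})$.
\end{proof}

\section{Comparison with the Gaussian process}\label{sec:gauss}

\subsection{Replacement of separated blocks}

\begin{proposition}\label{prop:lindeberg}
Let $X_1,\dots,X_J$ be separated, and let $[\Phi]\le1$. For all $\alpha$ outside a set of measure $R^{-1/20}$,
\[
\E[\Phi(X_1+\dots+X_J)]-\E[\Phi(G_1+\dots+G_J)]\ll L^{-\delta/4}.
\]
\end{proposition}

\begin{proof}
Let $\Phi_j(x)=\E_W[\Phi(x+G_{j+1}+\dots+G_J)]$. This function depends on $\tau$ but not on $\alpha$, and $[\Phi_j]\le1$. The difference to be estimated is the telescoping sum
\[
\sum_{j=1}^J\E\big[\Phi_j(S_{j-1}+X_j)-\Phi_j(S_{j-1}+G_j)\big].
\]
Expand both terms around $S_{j-1}$ to third order. Given $\tau$, the odd moments of $G_j$ vanish. With all derivatives evaluated at $S_{j-1}$, the $j$-th summand is
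\begin{equation}\label{eq:taylor}
\begin{aligned}
&\sum_a\E[\partial_a\Phi_j\cdot X_{j,a}]+\frac12\sum_{a,b}\E\big[\partial_{ab}\Phi_j\cdot(X_{j,a}X_{j,b}-C_{j,ab})\big]\\
&\qquad+\frac16\sum_{a,b,c}\E[\partial_{abc}\Phi_j\cdot X_{j,a}X_{j,b}X_{j,c}]+O\big(\E\|X_j\|^4+\E\|G_j\|^4\big).
\end{aligned}
\end{equation}
Each of $\partial_a\Phi_j$ and $\partial_{ab}\Phi_j$ is an admissible $g$ in Proposition~\ref{prop:decouple}. The first line has $O(L^{12})$ terms, so its modulus is negligible.

For the cubic term, put $g_a=\sum_{b,c}|\partial_{abc}\Phi_j|$. Then $\sum_ag_a\le1$, and each $g_a$ is admissible because $[\Phi_j]_4\le1$. Let $\kappa=L^{-\delta/4}$. We use the inequalities $3|xyz|\le|x|^3+|y|^3+|z|^3$ and $|x|^3\le\kappa x^2+\kappa^{-1}x^4$. They bound the cubic term in modulus by
\[
\sum_a\E\big[g_a|X_{j,a}|^3\big]\le\kappa\sum_a\E\big[g_aX_{j,a}^2\big]+\kappa^{-1}\E\|X_j\|^4.
\]
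By Proposition~\ref{prop:decouple}, we may replace $X_{j,a}^2$ on the right by $C_{j,aa}\le|\Lambda_j|/L$, with a negligible error.

We now sum \eqref{eq:taylor} over $j$, using $\sum_j|\Lambda_j|\le L$, $J\le L$ and Lemma~\ref{lem:fourth}. The result is
\[
\ll\kappa+\kappa^{-1}L^{-\delta/2}+\cE(\alpha)\ll L^{-\delta/4}+\cE(\alpha),
\]
with $\cE$ negligible. This proves the proposition.
\end{proof}

\subsection{Proof of the comparison theorem}\label{sec:comparison}

\begin{proof}[Proof of Theorem~\ref{thm:comparison}]
Let $G^{\rm long}$ and $G^{\rm short}$ be the sums of the Gaussian counterparts of the long and short blocks. The long bands cover $[0,L]$ except for a set of measure $O(Lr/w)$. Given $\tau$, every coordinate of $G^{\rm short}$ and of $G-G^{\rm long}$ is therefore a centred Gaussian of variance $O(L^{-\delta/24})$. Put $\e=L^{-\delta/96}$. A union bound over the coordinates gives
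\begin{equation}\label{eq:gausssmall}
\P(\|G^{\rm short}\|>\e)+\P(\|G-G^{\rm long}\|>\e)\ll1/L.
\end{equation}

We transfer the first of these bounds to $S^{\rm short}$. Let $\psi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,2]$ and to $1$ on $[3,\infty)$, and set
\[
\Psi(x)=\psi\Big(\e\log\sum_a\big(e^{x_a/\e^2}+e^{-x_a/\e^2}\big)\Big).
\]
By Lemma~\ref{lem:softmax}, we have $[\Psi]\ll\e^{-8}$. Moreover, $\Psi(x)=0$ when $\|x\|\le\e$, and $\Psi(x)=1$ when $\|x\|\ge5\e$. Apply Proposition~\ref{prop:lindeberg} to the short blocks. Outside a set of $\alpha$ of measure $R^{-1/20}$, we obtain
\[
\P(\|S^{\rm short}\|\ge5\e)\ll\e^{-8}L^{-\delta/4}+1/L\ll\e.
\]

Since $|\Phi(x)-\Phi(x')|\le\min(2,\|x-x'\|)$, this estimate and Lemma~\ref{lem:reduction}(i) give
\[
\E[\Phi(Z)]=\E[\Phi(S^{\rm long})]+O(\e).
\]
Likewise, \eqref{eq:gausssmall} gives $\E[\Phi(G)]=\E[\Phi(G^{\rm long})]+O(\e)$. Finally, apply Proposition~\ref{prop:lindeberg} to the long blocks. The total error is $O(L^{-\delta/96})$, outside a set of measure $2R^{-1/20}$. This implies the theorem for large $T$.
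\end{proof}

\subsection{Proofs of the main theorems}\label{sec:final}

Write $\ell=\log L$. We first work along the sequence $T_k=\exp(\sqrt k)$.

\begin{corollary}\label{cor:transfer}
For each $T=T_k$, let $\mathcal S_k$ be a family of at most $L^7$ smooth functions $A:\C^{\mathcal H}\to[-L,L]$. Suppose that $[A]_i\le\ell^{O(1)}$ for $1\le i\le4$, uniformly in $A$. Then, for almost every $\alpha\in[\delta,1]$ and all large $k$, we have
\[
\P(A(G)\le u-2/\ell)-1/\ell\le\P(A(Z)\le u)\le\P(A(G)\le u+2/\ell)+1/\ell
\]
for all $A\in\mathcal S_k$ and $u\in\R$.
\end{corollary}

\begin{proof}
Let $\psi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Consider the functions $\Phi=\psi(\ell(A-v))$, with $A\in\mathcal S_k$ and $v\in\ell^{-1}\Z\cap[-2L,2L]$. There are at most $L^9$ of them, and $[\Phi]\le\ell^{O(1)}$. By Theorem~\ref{thm:comparison}, the bound $|\E[\Phi(Z)]-\E[\Phi(G)]|\le1/\ell$ holds for all of them outside a set of measure $L^9\exp(-L^{\delta/100})$. These measures are summable, since $L=\sqrt k$. We apply the Borel--Cantelli lemma. For $|u|\le L$, we then place the indicator of $\{A\le u\}$ between two of the functions $\Phi$. For $|u|>L$, the claim is trivial.
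\end{proof}

Let $\rho$ be a smooth nondecreasing function with $\rho(u)=u$ for $u\le1$, and constant for $u\ge2$. Put $q(z)=\ell^2\rho(|z|^2/\ell^2)$. This function is $O(\ell^2)$, and its partial derivatives of orders $1$ to $4$ are $O(\ell)$. Also, $q(z)=|z|^2$ as soon as one of these two numbers is less than $\ell^2$. For
\begin{equation}\label{eq:Hrange}
L^{-1+\delta}\le H\le L^{1-\delta},
\end{equation}
let $\mathcal H_H=\mathcal H\cap[-H,H]$. Given $\gamma>0$ and $\varphi\in C_c^\infty(\C)$, define
\begin{gather*}
\mathcal M_H(x)=\frac1{\ell^2}\log\sum_{h\in\mathcal H_H}e^{\ell^2q(x(h))},\qquad
\mathcal A_{\gamma,H}(x)=\log\bigg(\frac1{|\mathcal H_H|}\sum_{h\in\mathcal H_H}e^{\gamma q(x(h))}\bigg),\\
\mathcal B_{\varphi,H}(x)=\frac1{|\mathcal H_H|}\sum_{h\in\mathcal H_H}\varphi(x(h)).
\end{gather*}
There are $O(L^6)$ distinct sets $\mathcal H_H$. For fixed $\gamma$ and $\varphi$, Lemma~\ref{lem:softmax} and the chain rule show that these functions satisfy the hypotheses of Corollary~\ref{cor:transfer}.

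Let $\mathcal D\subset C_c^\infty(\C)$ be countable and uniformly dense in $C_c(\C)$. From now on, we fix $\alpha$ such that the conclusion of the corollary holds for these functions, for every rational $\delta\in(0,\alpha)$, every rational $\gamma>0$ and every $\varphi\in\mathcal D$. This excludes a null set. Given $\theta$, we take a rational $\delta$ with $0<\delta<\min(\alpha,1-|\theta|)$.

\begin{proof}[Proof of Theorem~\ref{thm:max}]
Let $T=T_k$. All estimates are uniform for $H$ in the range \eqref{eq:Hrange}. The process $G(h)$ has the law of $\cG(Lh)$, where $\cG$ is the stationary process of Lemma~\ref{lem:gauss}. By that lemma, $\max_{|h|\le H}|G(h)|^2-b(2HL)$ converges to the Gumbel law. In particular, the maximum is at most $3\ell$ with probability $1-o(1)$. By Lemmas~\ref{lem:softmax} and~\ref{lem:reduction}(ii), with probability $1-o(1)$,
\[
\mathcal M_H(G)=\max_{|h|\le H}|G(h)|^2+O(1/\ell).
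\]
The Gumbel law is continuous, so Corollary~\ref{cor:transfer} shows that $\mathcal M_H(Z)-b(2HL)$ converges to it as well.

It follows that $q(Z(h))\le\mathcal M_H(Z)\le3\ell$ on $\mathcal H_H$ with probability $1-o(1)$. On this event, $q(Z(h))=|Z(h)|^2$ on $\mathcal H_H$. The same two lemmas now give, with probability $1-o(1)$,
\begin{equation}\label{eq:maxZ}
\max_{|h|\le H}|Z(h)|^2=\mathcal M_H(Z)+O(1/\ell)\le4\ell.
\end{equation}
Hence $\max_{|h|\le H}|Z(h)|^2-b(2HL)$ converges to the Gumbel law along $T_k$.

Now let $T_k\le T<T_{k+1}$, and keep $L=\log T_k$. Since $T_{k+1}/T_k\to1$, the uniform laws on $[T,2T]$ and $[T_k,2T_k]$ are at total variation distance $o(1)$. The value $H=\log^\theta T$ satisfies \eqref{eq:Hrange} for large $k$. Also, $\log T=L+o(1)$. By \eqref{eq:maxZ}, normalizing with $\log T$ in place of $L$ thus changes $Z$ and $|Z|^2$ by $o(1)$ on $[-H,H]$. It remains to note that
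\[
b(2HL)=\log2+(1+\theta)\ell+\tfrac12\log\big((1+\theta)\ell\big)-\tfrac12\log(12\pi)+o(1)=m_\theta(T)+o(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moments}]
As in the last paragraph, it suffices to work with $T=T_k$, uniformly for $H$ in \eqref{eq:Hrange}. Let $F$ be either $Z$ or $G$, and write
\[
I_\gamma(F)=\frac1{2H}\int_{-H}^He^{\gamma|F(h)|^2}\rd h.
\]
We have seen that $|F|^2\le4\ell$ on $[-H,H]$ with probability $1-o(1)$. By Lemma~\ref{lem:reduction}(ii), it follows that, with probability $1-o(1)$,
\[
\mathcal A_{\gamma,H}(F)=\log I_\gamma(F)+O(1),\qquad\mathcal B_{\varphi,H}(F)=\frac1{2H}\int_{-H}^H\varphi(F(h))\rd h+o(1).
\]
Corollary~\ref{cor:transfer} and Lemma~\ref{lem:gauss} now yield three facts. First, (i) holds for $\varphi\in\mathcal D$, and hence for every $\varphi\in C_c(\C)$. Second, $I_\gamma(Z)$ is bounded in probability for rational $0<\gamma<1$. Third, $I_\gamma(Z)=(HL)^{\gamma-1+o(1)}$ with probability $1-o(1)$ for rational $\gamma\ge1$. The third fact gives (ii), since $I_\gamma$ is increasing in $\gamma$.

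Finally, let $\varphi(z)\ll e^{\gamma|z|^2}$ with $\gamma<1$, and choose a positive rational $\gamma'\in(\gamma,1)$. The points where $|Z(h)|>K$ contribute $O(e^{-(\gamma'-\gamma)K^2}I_{\gamma'}(Z))$ to the average of $|\varphi(Z)|$. We multiply $\varphi$ by a continuous cutoff equal to $1$ on $|z|\le K$, apply the first two facts, and let $K\to\infty$. This proves (i). The choice $\varphi(z)=|z|^\beta$ gives \eqref{eq:localmoments}.
\end{proof}

\appendix

\section{Auxiliary estimates}

We use the approximate functional equation in the following form, see \citet{GLS} and \citet{Miyagawa}.

\begin{lemma}\label{lem:afe}
Uniformly for $\delta\le\alpha\le1$ and large $t$, with $\omega(t)=(t/2\pi)^{-\ii t}e^{\ii(t+\pi/4)}$,
\[
\zeta(\tfrac12+\ii t,\alpha)=\sum_{0\le n\le\sqrt{t/2\pi}}\frac1{(n+\alpha)^{1/2+\ii t}}+\omega(t)\sum_{1\le n\le\sqrt{t/2\pi}}\frac{e(-n\alpha)}{n^{1/2-\ii t}}+O(t^{-1/4}\log t).
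\]
\end{lemma}

Two elementary inequalities appear repeatedly. For any interval $I$ and any real $\xi$,
\begin{equation}\label{eq:osc}
\E\big[\mathbf 1_{\tau\in I}\,e^{\ii\xi\tau}\big]\ll\min\Big(1,\frac1{T|\xi|}\Big).
\end{equation}
For $p\ge1$ and a $C^1$ function $f$ on an interval $I$ of length at least $1$,
\begin{equation}\label{eq:sobolev}
\sup_I|f|^p\ll_p\int_I\big(|f|^p+|f'|^p\big).
\end{equation}

\begin{lemma}\label{lem:meanvalue}
Let $\lambda_n=\log(n+\alpha)$ for $n\ge0$, or $\lambda_n=-\log n$ for $n\ge1$. For any complex numbers $a_n$ and any intervals $I_n$,
\[
\E\Big|\sum_{n\le\sqrt T}a_n\mathbf 1_{\tau\in I_n}e^{-\ii\lambda_n\tau}\Big|^2\ll\sum_n|a_n|^2.
\]
\end{lemma}

\begin{proof}
We have $|\lambda_n-\lambda_{n'}|\gg|n-n'|/\sqrt T$. By \eqref{eq:osc}, the terms with $n\ne n'$ contribute $O(LT^{-1/2}\sum|a_n|^2)$.
\end{proof}

The next lemma describes the smoothed maximum, cf.\ \citet{Chatterjee} and \citet{CCK}.

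\begin{lemma}\label{lem:softmax}
Let $F(y)=\log\sum_{i=1}^me^{y_i}$ on $\R^m$. Then $0\le F(y)-\max_iy_i\le\log m$, and $[F]_k\ll1$ for $1\le k\le4$, uniformly in $m$.
\end{lemma}

\begin{proof}
The first claim is immediate. Let $\iota$ be a random index equal to $i$ with probability $e^{y_i-F(y)}$. Then $\partial_{i_1}\cdots\partial_{i_k}F$ is the joint cumulant of the indicators $\mathbf 1_{\iota=i_1},\dots,\mathbf 1_{\iota=i_k}$. It is a fixed linear combination, over the partitions of $\{1,\dots,k\}$, of products of joint moments. Each product is nonnegative and sums to $1$ over $i_1,\dots,i_k$.
\end{proof}

The last lemma collects the facts we need about the Gaussian model.

\begin{lemma}\label{lem:gauss}
Let $\cG(x)=\int_0^1e^{-\ii\lambda x}\rd W(\lambda)$ and $b(X)=\log X+\frac12\log\log X-\frac12\log(12\pi)$. As $X\to\infty$, the following hold.
\begin{enumerate}
\item[(i)] $\P(\max_{[0,X]}|\cG|^2\le b(X)+y)\to\exp(-e^{-y})$ for every $y\in\R$.
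\item[(ii)] If $\E|\varphi(\cG(0))|<\infty$, then $X^{-1}\int_0^X\varphi(\cG)\to\E[\varphi(\cG(0))]$ in probability.
\item[(iii)] If $\gamma\ge1$, then $X^{-1}\int_0^Xe^{\gamma|\cG|^2}=X^{\gamma-1+o(1)}$ with probability $1-o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We quote the limit theorem for $\chi^2$ processes of \citet{Lindgren}. Let $\xi_1,\xi_2$ be independent centred stationary Gaussian processes with the same smooth covariance function $K$. Suppose that $K(0)=1$, that $\lambda_2=-K''(0)>0$, and that $K(x)\log x\to0$ as $x\to\infty$. If $X,u\to\infty$ in such a way that $X\sqrt{\lambda_2u/2\pi}\,e^{-u/2}\to\mu$, then
\[
\P\Big(\max_{[0,X]}(\xi_1^2+\xi_2^2)\le u\Big)\to e^{-\mu}.
\]
The real and imaginary parts of $\sqrt2\,e^{\ii x/2}\cG(x)$ are such processes, with $K(x)=\sin(x/2)/(x/2)$ and $\lambda_2=1/12$. The choice $u=2(b(X)+y)$ gives $\mu=e^{-y}$, which proves (i).

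The covariance of $\cG$ tends to zero, so $\cG$ is mixing. Part (ii) is then the ergodic theorem.

For (iii), fix a small $\e>0$. Parts (i) and (ii) give, with probability $1-o(1)$,
\[
\frac1X\int_0^Xe^{\gamma|\cG|^2}\le e^{(\gamma-1+\e)\max|\cG|^2}\cdot\frac1X\int_0^Xe^{(1-\e)|\cG|^2}\le X^{\gamma-1+2\e}.
\]
By \eqref{eq:sobolev} with $p>1/\e$, we also have $\max_{[0,X]}|\cG'|\le X^\e$ with probability $1-o(1)$. Together with (i), this shows that $|\cG|^2\ge\log X$ on an interval of length $X^{-2\e}$ containing the maximizer. The average is therefore at least $X^{\gamma-1-2\e}$.
\end{proof}

\end{document}
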